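\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\RO}{\operatorname{RO}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}

\begin{document}

\title[Automatic continuity of group actions]{Ample generics and automatic continuity of group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Say that a Polish group has automatic continuity for actions if each of its actions by homeomorphisms on a second countable space is jointly continuous. We prove that every Polish group with ample generics has this property, which answers a question of Kechris and Rosendal. We deduce the same for the unitary group, the group of measure preserving transformations, and the isometry group of the Urysohn space.

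We then show that the property also occurs among infinite compact groups. A countable product of finite simple groups has it if and only if the least degrees of faithful linear representations of the factors tend to infinity. In particular, every homomorphism from the compact group $\prod_{n\geq 5}\Alt(n)$ into a separable group is continuous. For all of these groups, every action on the category algebra is induced by a continuous action on a compact metrizable space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a Polish group, and let $X$ be a topological space. An {\em action by homeomorphisms} of $G$ on $X$ is a homomorphism from the abstract group $G$ into the group of homeomorphisms of $X$. No regularity in the group variable is assumed. We call the action {\em continuous} if the map $G\times X\to X$ is jointly continuous. We say that $G$ has {\em automatic continuity for actions} if each of its actions by homeomorphisms on a second countable space is continuous. This implies {\em automatic continuity} in the usual sense, that is, the continuity of all homomorphisms from $G$ into separable topological groups.

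The group $G$ has {\em ample generics} if, for each $n\geq 1$, its action on $G^n$ by simultaneous conjugation has a comeager orbit. The notion goes back to Hodges, Hodkinson, Lascar, and Shelah \cite{HHLS}, and its general theory is due to Kechris and Rosendal \cite{KR}. Examples include $S_\infty$, the automorphism group of the random graph, the isometry group of the rational Urysohn space (Solecki \cite{So}), and the homeomorphism group of the Cantor space (Kwiatkowska \cite{Kw}). Ka\"{i}chouh and Le Ma\^{i}tre \cite{KLM} found connected examples by showing that ample generics pass from $G$ to the group $L_0(G)$ of measurable functions $[0,1]\to G$, taken with convergence in measure. Kwiatkowska and Malicki \cite{KM}, whose paper is our starting point, proved the converse, and found general obstructions to the existence of ample generics.

Much of the interest in this property comes from the theorem of Kechris and Rosendal that it implies automatic continuity. As recalled in \cite{KM}, it follows that actions by isometries on separable metric spaces are continuous. The same holds for actions by homeomorphisms on locally compact Polish spaces. In both cases, the action is a homomorphism into a separable topological group that itself acts continuously. This argument is not available for a general Polish space. For instance, the homeomorphism group of the irrationals carries no Polish group topology (Rosendal \cite{R1}). Among the problems that close \cite{KR} is the question whether an action by homeomorphisms of a group with ample generics on a Polish space must nevertheless be continuous. In Section 3, we answer it positively (Theorem \ref{th:Ample}): {\em every Polish group with ample generics has automatic continuity for actions}.

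In Section 4, we extend this result (Theorem \ref{th:Metric}) to three groups all of whose conjugacy classes are meager: the group of measure preserving transformations, the unitary group, and the isometry group of the Urysohn space. This strengthens the automatic continuity theorems of Ben Yaacov, Berenstein, and Melleray \cite{BBM}, Tsankov \cite{Ts}, and Sabok \cite{Sa}, respectively.

In Section 5, we turn to compact groups. By a theorem of Wesolek \cite{We}, a non-trivial locally compact Polish group never has a comeager conjugacy class. The problem of whether a non-discrete locally compact Polish group can still have automatic continuity is discussed in \cite{R2}, \cite{TZ}, and \cite{LMW}, and we are not aware of any earlier example. The closest results are due to Thomas \cite{Th}, who determined when all subgroups of countable index in a product of finite non-abelian simple groups are open, and to Le Ma\^{i}tre and Wesolek \cite{LMW}, who proved weaker forms of automatic continuity for profinite branch groups. We characterize the products of finite simple groups that have automatic continuity, and show that all of them have it for actions (Theorem \ref{th:Simple}). In particular, {\em the compact group $\prod_{n\geq 5}\Alt(n)$ has automatic continuity for actions}. The same argument applies to some groups $L_0(\Gamma)$ without ample generics (Corollary \ref{co:L0}).

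In Section 6, we show that for each of the above groups, every action on the algebra of Borel sets of reals modulo meager sets comes from a continuous action on a compact metrizable space (Theorem \ref{th:Category}).

The common idea is that an action on a second countable space, although it provides no separable group topology, does provide a group of sequences that converge to the identity. The pigeonhole principle produces some of these sequences, and conjugation by a single element turns them into prescribed ones. In Section 3, this element is built by following one branch of the tree construction from \cite{HHLS} and \cite{KR}. The plan of Section 4, which treats stabilizers of finite sets first, follows Sabok \cite{Sa} and Malicki \cite{Ma}; see also \cite{RSu}. The use of nilpotent groups of class two in Section 5 has a precedent in McKenzie's work \cite{Mc} on groups that do not embed in $S_\infty$.

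\section{Preliminaries}

\subsection{Negligible sequences}
We assume no separation axioms on the spaces that are acted upon. The identity of a group is denoted by $e$. Suppose that a group $G$ acts on $X$ by homeomorphisms. A sequence $(g_n)$ in $G$ is {\em negligible} if
\[ g_nx_n\to x \quad\text{and}\quad g_n^{-1}x_n\to x \qquad\text{whenever } x_n\to x \text{ in } X. \]

\begin{lemma}\label{le:Negl}
\begin{enumerate}
\item Negligible sequences form a subgroup of $G^\NN$. It is closed under taking subsequences, and under conjugating all terms by one element of $G$.
\item If every subsequence of $(g_n)$ has a negligible subsequence, then $(g_n)$ is negligible.
\item If $G$ is Polish and $X$ is second countable, then the action is continuous if and only if every sequence converging to $e$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), products, inverses, and conjugates are immediate from the definition. For a subsequence, put $x_n=x$ at the omitted indices. For (2), suppose that $x_n\to x$, and that $g_nx_n$, or $g_n^{-1}x_n$, stays outside a neighborhood of $x$ along an infinite set of indices. Then no subsequence indexed within this set is negligible. For (3), the space $G\times X$ is first countable, so it suffices to test continuity on sequences. If $g_n\to g$, write $g_nx_n=g\big((g^{-1}g_n)x_n\big)$.
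\end{proof}

Let us also check that automatic continuity for actions implies automatic continuity. If $\phi\colon G\to H$ is a homomorphism into a separable group, and $d$ is a continuous left-invariant pseudometric on $H$, then $G$ acts through $\phi$ by left translations on the second countable space $(H,d)$. Hence $\phi$ is continuous with respect to $d$, and such pseudometrics generate the topology of $H$.

\subsection{Baire category and generic tuples}
For the standard facts on Baire category, see \cite{K}. Let $G$ be a Polish group. A set $A\subseteq G$, which need not have the Baire property, is {\em thick at} $f\in G$ if there is an open $O\ni f$ such that $A$ is non-meager in every non-empty open subset of $O$.

\begin{lemma}\label{le:Thick}
Every $A\subseteq G$ is thick at all but meagerly many of its points.
\end{lemma}

\begin{proof}
Let $O_0$ be the union of all basic open sets in which $A$ is meager. Then $A$ is thick at every point outside $\overline{O_0}$. Both $A\cap O_0$ and $\overline{O_0}\setminus O_0$ are meager.
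\end{proof}

If $G$ has ample generics, we call a tuple {\em generic} if its orbit under simultaneous conjugation is comeager. The next lemma is standard.

\begin{lemma}\label{le:Generic}
Suppose that $G$ has ample generics, $\bar f$ is a generic tuple, and $C$ is its centralizer. Then $E=\{u\in G\colon (\bar f,u)\text{ is generic}\}$ is comeager. For every $u\in E$ and every open neighborhood $V$ of $e$ in $C$, the set $\{cuc^{-1}\colon c\in V\}$ is comeager in some non-empty open subset of $G$.
\end{lemma}

\begin{proof}
By the Kuratowski--Ulam theorem, $E$ is comeager for some generic tuple of the given length, and hence, by conjugation, for all of them. The set $E$ is a single $C$-orbit, and countably many left translates of $V$ cover $C$. So $\{cuc^{-1}\colon c\in V\}$ is non-meager. It is analytic, and therefore has the Baire property.
\end{proof}

\section{Actions of groups with ample generics}

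This section is devoted to the question of Kechris and Rosendal.

\begin{theorem}\label{th:Ample}
Let $G$ be a Polish group with ample generics. Then every action of $G$ by homeomorphisms on a second countable space is continuous.
\end{theorem}

Applying the theorem to the action of $G$ on itself, we obtain a description of the topology of $G$.

\begin{corollary}
If $G$ has ample generics, then its topology is the finest second countable topology on $G$ that is invariant under left translations.
\end{corollary}

Together with the result of \cite{KLM} quoted in the introduction, the theorem also gives connected examples.

\begin{corollary}
If $G$ has ample generics, then $L_0(G)$ has automatic continuity for actions.
\end{corollary}

By a {\em filtration} of a group $G$ we mean a decreasing sequence $(\sim_n)$ of equivalence relations on the set $G$, each with finitely many classes. We write $[f]_n$ for the $\sim_n$-class of $f$, and put
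\[ W_n(f)=[f]_n^{-1}\,[f]_n. \]
These sets are symmetric, and they decrease with $n$. We split the proof of Theorem \ref{th:Ample} into two claims. The first concerns only the action, and the second only the group.

\begin{claim}\label{cl:Filtration}
Let a group $G$ act by homeomorphisms on a second countable space $X$. There is a filtration of $G$ such that for all $f\in G$, $x\in X$, and every neighborhood $U$ of $x$, there are $n$ and a neighborhood $U'$ of $x$ with $W_n(f)U'\subseteq U$. In particular, for each $f$, every sequence $(w_n)$ with $w_n\in W_n(f)$ is negligible.
\end{claim}

\begin{claim}\label{cl:Factor}
Let $G$ be a Polish group with ample generics, equipped with an arbitrary filtration, and let $g_k\to e$. There are $f,h\in G$, indices $k_1<k_2<\ldots$, and $v_n,w_n\in W_n(f)$ such that $g_{k_n}=v_n\,hw_nh^{-1}$ for all $n$.
\end{claim}

By the two claims and Lemma \ref{le:Negl}(1), every sequence converging to $e$ has a negligible subsequence. Theorem \ref{th:Ample} then follows from parts (2) and (3) of that lemma.

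\subsection{Proof of Claim \ref{cl:Filtration}}
Let $(B_i)$ be a countable basis of $X$. Put $f\sim_n g$ if
\[ f^{\epsilon}B_i\subseteq B_j \iff g^{\epsilon}B_i\subseteq B_j \qquad\text{for all } i,j\leq n \text{ and } \epsilon=\pm1. \]
This is a filtration. Given $f$, $x$, and $U$, choose successively basic sets $B_i\ni x$, $B_j\ni fx$, and $B_k\ni x$ such that
\[ B_i\subseteq U,\qquad f^{-1}B_j\subseteq B_i,\qquad fB_k\subseteq B_j. \]
If $n\geq i,j,k$ and $g,h\in[f]_n$, then $g^{-1}hB_k\subseteq g^{-1}B_j\subseteq U$. So $U'=B_k$ works. The last statement follows because the sets $W_n(f)$ are symmetric and decreasing. \qed

\subsection{Proof of Claim \ref{cl:Factor}}
The filtration has countably many classes altogether. By Lemma \ref{le:Thick}, we can therefore fix a generic $f\in G$ such that every $[f]_n$ is thick at $f$. Let $d$ be a complete compatible metric on $G$. Starting from $h_0=e$ and $k_0=0$, we construct $h_n,u_n\in G$, $f_n\in[f]_n$, and $k_n>k_{n-1}$ such that
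\begin{enumerate}
\item[(a)] the tuple $(f,u_1,\ldots,u_n)$ is generic;
\item[(b)] $h_n$ commutes with $f$, and $h_nf_ih_n^{-1}=u_i$ for $1\leq i\leq n$;
\item[(c)] $u_n\in[f]_n\,g_{k_n}$;
\item[(d)] $d(h_n,h_{n-1})<2^{-n}$.
\end{enumerate}

Suppose that this has been done up to $n-1$. As $h_{n-1}$ commutes with $f$, the set $A=h_{n-1}[f]_nh_{n-1}^{-1}$ is thick at $f$. As $g_k\to e$, we can choose $k_n>k_{n-1}$ so that $B=[f]_ng_{k_n}$ is thick at $f$ as well. Fix an open set $O\ni f$ witnessing both facts.

By Lemma \ref{le:Generic}, there is $u\in A\cap O$ such that $(f,u_1,\ldots,u_{n-1},u)$ is generic. Let $C$ be the centralizer of $(f,u_1,\ldots,u_{n-1})$, and let
\[ V=\{c\in C\colon cuc^{-1}\in O \text{ and } d(ch_{n-1},h_{n-1})<2^{-n}\}. \]
By the same lemma, $\{cuc^{-1}\colon c\in V\}$ is comeager in a non-empty open subset of $O$, so it meets $B$. Fix $c\in V$ with $cuc^{-1}\in B$, and put
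\[ u_n=cuc^{-1},\qquad h_n=ch_{n-1},\qquad f_n=h_{n-1}^{-1}uh_{n-1}. \]
Then $f_n\in[f]_n$ because $u\in A$. Conditions (a) and (b) hold because $c\in C$, while (c) and (d) hold by the choice of $c$.

Let $h=\lim_n h_n$. By (b), $h$ commutes with $f$, and $hf_nh^{-1}=u_n$ for every $n$. By (c), $u_n=f_n'g_{k_n}$ for some $f_n'\in[f]_n$. Thus
\[ g_{k_n}=(f_n')^{-1}hf_nh^{-1}=\big((f_n')^{-1}f\big)\,h\big(f^{-1}f_n\big)h^{-1}, \]
which is the required factorization. \qed

\section{Automorphism groups of metric structures}

In this section, $M$ is the separable infinite-dimensional complex Hilbert space, the measure algebra of the Lebesgue measure $\mu$ on $[0,1]$, or the Urysohn space. We let $G=\Aut(M)$, with the topology of pointwise convergence. For a finite set or tuple $F$ in $M$, we denote by $G_F$ its pointwise stabilizer. For finite tuples, we write $\bar a\equiv\bar b$ if they have, respectively, the same Gram matrix, the same measures of Boolean combinations, or the same distances. In all three cases, this holds exactly when $g\bar a=\bar b$ for some $g\in G$.

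A {\em form} of $M$ is a countable dense set $D\subseteq M$ such that, for some countable real closed field $K\subseteq\RR$, the relevant one of the following conditions holds:
\begin{itemize}
\item $D$ is a $K(i)$-linear subspace with inner products in $K(i)$;
\item $D$ is a subalgebra with measures in $K$, and below each $a\in D$ there are elements of $D$ of every measure in $K\cap[0,\mu(a)]$;
\item $D$ has distances in $K$, and it realizes every one-point metric extension of a finite subset of $D$ with distances in $K$.
\end{itemize}
By enlarging $K$ and $D$ alternately, we see that every countable subset of $M$ lies in a form. The field $K$ is determined by $D$, and the union of an increasing sequence of forms is a form. We view $D$ as a countable structure: an inner product space over $K(i)$, a Boolean algebra with a measure, or a metric space. By a back-and-forth argument, every isomorphism between finitely generated substructures of $D$ extends to an automorphism. We give $\Aut(D)$ the topology of pointwise convergence on the discrete set $D$. Extension by continuity defines a homomorphism $\Aut(D)\to G$.

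The following lemma is an instance of the method of \cite{HHLS}; compare \cite{KR}, \cite{So}, and \cite{Sa}. We include the argument because we need it for an arbitrary $K$.

\begin{lemma}\label{le:Forms}
For every form $D$, the group $\Aut(D)$ has ample generics.
\end{lemma}

\begin{proof}
All substructures in this proof are finitely generated. We use two properties of $D$.

The first is the Hrushovski property: every substructure $A$ lies in a substructure $B$ such that all isomorphisms between substructures of $A$ extend to automorphisms of $B$. For inner product spaces, take $B=A$ and use the Gram--Schmidt process. For metric spaces, this is the theorem of Solecki \cite{So}, which provides a finite $B$ with distances in the additive semigroup generated by those of $A$. For measure algebras, let $E$ be the $\QQ$-span of the measures of the atoms of $A$. These measures lie in the open half-space of $E\otimes_\QQ\RR$ on which the evaluation map to $\RR$ is positive. Hence they lie in the interior of a simplicial cone whose generators belong to this half-space, and we can perturb the generators into $E$. After rescaling, we get positive $\QQ$-independent $t_1,\ldots,t_s\in K$ such that every atom of $A$ splits into pieces with measures among the $t_i$. Let $B$ be generated by these pieces. Elements of $B$ of equal measure contain equally many pieces of each size, so $B$ is as required.

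The second is amalgamation with automorphisms. If $A\subseteq B,C$ are substructures, then $B$ can be moved by an automorphism fixing $A$ pointwise to a position in which any automorphisms of $B$ and $C$ that restrict to the same automorphism of $A$ have a common extension. It suffices to make $B$ and $C$ orthogonal over $A$, relatively independent over $A$, or to arrange that $d(b,c)=\min_{a\in A}(d(b,a)+d(a,c))$. If $A$ is the empty metric space, take $d(b,c)$ to be a large constant.

Now fix $n$. A {\em system} is a substructure with an $n$-tuple of its automorphisms; there are countably many systems. Call $\bar f\in\Aut(D)^n$ {\em rich} if every finite set lies in an $\bar f$-invariant substructure, and every system extending $(A,\bar f|_A)$, where $A$ is an $\bar f$-invariant substructure, embeds over $A$ into $(D,\bar f)$. By the two properties, the rich tuples form a countable intersection of dense open sets. Any two of them are conjugate, by a back-and-forth construction starting from the substructure generated by the empty set.
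\end{proof}

\begin{lemma}\label{le:Stab}
Let $G$ act by homeomorphisms on a second countable space $X$, and let $U$ be a neighborhood of $x\in X$. There are a finite $F\subseteq M$ and a neighborhood $U'$ of $x$ such that $G_FU'\subseteq U$.
\end{lemma}

\begin{proof}
Suppose not, and fix a decreasing neighborhood basis $(U_n)$ at $x$. We construct forms $D_1\subseteq D_2\subseteq\ldots$, each with a fixed enumeration. Given $D_1,\ldots,D_n$, let $F_n$ consist of the first $n$ elements of each of them. Choose $g_n\in G_{F_n}$ and $x_n\in U_n$ with $g_nx_n\notin U$. Let $D_{n+1}$ be a form containing $D_n$ and all $g_i^{\pm1}D_n$, $i\leq n$.

The form $D=\bigcup_nD_n$ is invariant under every $g_n$, and $g_n|_D\to e$ in $\Aut(D)$. The group $\Aut(D)$ acts on $X$ through $G$, and this action is continuous by Lemma \ref{le:Forms} and Theorem \ref{th:Ample}. Hence $g_nx_n\to x$, a contradiction.
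\end{proof}

\begin{lemma}\label{le:Three}
For every finite $F\subseteq M$, there is an open set $\Omega\subseteq G^2$ with $(e,e)\in\overline{\Omega}$ such that $G_F\,G_{vF}\,G_{wF}$ is a neighborhood of $e$ for all $(v,w)\in\Omega$.
\end{lemma}

\begin{proof}
Replace $F$ with a tuple $\bar a=(a_1,\ldots,a_r)$ having the same stabilizer: an orthonormal basis of its span, the atoms of the algebra that it generates, or an enumeration of $F$. Fix $v,w,g\in G$, and suppose that there are tuples $\bar b_0,\bar b_1,\bar b_2$ in $M$ with
\begin{equation}\label{eq:Three}
(\bar b_0,\bar b_1)\equiv(\bar a,v\bar a),\quad (\bar b_1,\bar b_2)\equiv(v\bar a,w\bar a),\quad (\bar b_0,\bar b_2)\equiv(\bar a,gw\bar a).
\end{equation}
After applying an automorphism, we have $\bar b_0=\bar a$ and $\bar b_2=gw\bar a$. Choose $s,t\in G$ with $s(\bar a,v\bar a)=(\bar b_0,\bar b_1)$ and $t(v\bar a,w\bar a)=(\bar b_1,\bar b_2)$. Then
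\[ g=s\,(s^{-1}t)\,(t^{-1}g)\in G_{\bar a}\,G_{v\bar a}\,G_{w\bar a}. \]
So it suffices to define $\Omega$ in such a way that, for $(v,w)\in\Omega$, condition \eqref{eq:Three} can be met for all $g$ close to $e$.

{\em The Hilbert space.} Let $\Omega$ be the open set of pairs for which the $3r$ vectors $\bar a,v\bar a,w\bar a$ are linearly independent. Small rotations of $\bar a$ towards two further orthonormal tuples, orthogonal to $\bar a$ and to each other, show that $(e,e)\in\overline{\Omega}$. For $(v,w)\in\Omega$, the Gram matrix of the $3r$ vectors is positive definite. If $g$ is close to $e$, it remains so when the inner products between $\bar a$ and $w\bar a$ are replaced by those between $\bar a$ and $gw\bar a$. Vectors with the new Gram matrix satisfy \eqref{eq:Three}.

{\em The measure algebra.} Let $\Omega$ be the open set of pairs for which all the numbers $p_{ijk}=\mu(a_i\wedge va_j\wedge wa_k)$ are positive. Take $c_i\leq a_i$ of equal small positive measure, and take $v,w$ supported on $\bigvee_ic_i$ that make the partitions $(c_i)$, $(vc_i)$, $(wc_i)$ of this set independent. This shows that $(e,e)\in\overline{\Omega}$. For $(v,w)\in\Omega$, the matrix
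\[ \delta_{ik}=\mu(a_i\wedge gwa_k)-\mu(a_i\wedge wa_k) \]
has zero row and column sums. If $g$ is close to $e$, the numbers $p_{ijk}+\delta_{ik}/r$ are positive. Three partitions with this joint distribution satisfy \eqref{eq:Three}.

{\em The Urysohn space.} Let $\Omega$ be the open set of pairs for which the $3r$ points $\bar a,v\bar a,w\bar a$ are distinct, and any three of these points that do not all belong to one of the three tuples satisfy strict triangle inequalities. Given a finite $F'\supseteq F$ and $\epsilon>0$, consider three copies of $F'$, with distance $\sqrt{d(a,b)^2+\epsilon^2}$ between points $a$ and $b$ taken in different copies. This is the $\ell_2$-product of $F'$ with an equilateral triangle, so every degenerate triangle with distinct vertices lies within one copy. Embed this space in $M$ so that the first copy is $F'$ itself, and let $v,w\in G$ map the first copy to the other two. Then $(v,w)\in\Omega$, and $v,w$ move the points of $F'$ by $\epsilon$. Hence $(e,e)\in\overline{\Omega}$. For $(v,w)\in\Omega$ and $g$ close to $e$, replacing each $d(a_i,wa_k)$ by $d(a_i,gwa_k)$ still gives a metric on $3r$ points. Any copy of it in $M$ satisfies \eqref{eq:Three}.
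\end{proof}

\begin{theorem}\label{th:Metric}
The unitary group, the group of measure preserving transformations of $[0,1]$, and the isometry group of the Urysohn space have automatic continuity for actions.
\end{theorem}

\begin{proof}
Let $G$ act by homeomorphisms on a second countable space $X$. It suffices to prove continuity at $(e,x)$ for a given $x\in X$. Take the filtration from Claim \ref{cl:Filtration}, and use Lemma \ref{le:Thick} to fix $f\in G$ such that every $[f]_n$ is thick at $f$. Then each $W_n(f)$ is dense in some open neighborhood of $e$.

Put $S(F,n)=G_F\cup W_n(f)$. These sets decrease as $F$ and $n$ increase. By Claim \ref{cl:Filtration} and Lemma \ref{le:Stab}, for each neighborhood $U$ of $x$ there are $F$, $n$, and a neighborhood $U'$ of $x$ with $S(F,n)U'\subseteq U$. Applying this seven times, we can even arrange that $S(F,n)^7U'\subseteq U$. Let $\Omega$ be given by Lemma \ref{le:Three} for this $F$. It contains a pair $(v,w)$ with $v,w\in W_n(f)$. Therefore $S(F,n)^7$ contains $G_F\,vG_Fv^{-1}\,wG_Fw^{-1}$, which is a neighborhood of $e$.
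\end{proof}

\section{Compact groups and groups of measurable functions}

In the absence of generic tuples, we obtain the conjugating element from an algebraic condition. Call an element $z$ of a group $\Gamma$ {\em $m$-flexible} if there are $b_1,\ldots,b_m\in\Gamma$ such that for every $T\subseteq\{1,\ldots,m\}$ some $h\in\Gamma$ satisfies
\[ hb_sh^{-1}=\begin{cases} b_sz & \text{if } s\in T,\\ b_s & \text{if } s\notin T.\end{cases} \]
The identity is $m$-flexible for every $m$, and $m$-flexibility is preserved by homomorphisms, in particular by conjugation.

The basic example is the Heisenberg group $H_m$. It is generated by the following permutations of $\FF_2^m\times\FF_2$, where $e_1,\ldots,e_m$ is the standard basis:
\begin{gather*}
b_s(y,t)=(y+e_s,t),\qquad z(y,t)=(y,t+1),\\
h_T(y,t)=\Big(y,\ t+\sum_{s\in T}y_s\Big).
\end{gather*}
Here the $b_s$ and $h_T$ witness that the fixed-point-free involution $z$ is $m$-flexible.

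For an element $g$ of a product $\prod_nG_n$, and $I\subseteq\NN$, let $g^I$ be the element that agrees with $g$ on $I$ and equals $e$ elsewhere. We put $\min\emptyset=\infty$.

\begin{lemma}\label{le:Flex}
Let a product of groups $G=\prod_nG_n$ act by homeomorphisms on a second countable space. Let $z\in G$ be such that $z(n)$ is $2^{m_n}$-flexible in $G_n$, where $m_n\to\infty$. If $\min I_j\to\infty$, then $(z^{I_j})_j$ is negligible.
\end{lemma}

\begin{proof}
Index the witnesses for $z(n)$ as $b_{n,s}$, $s\in\{0,1\}^{m_n}$. For $\alpha\in\{0,1\}^\NN$, define $b_\alpha\in G$ by $b_\alpha(n)=b_{n,\alpha|m_n}$, where $\alpha|m$ is the initial segment of length $m$. Take the filtration from Claim \ref{cl:Filtration}. For each $j$, the equivalence relation
\[ \alpha|j=\beta|j \quad\text{and}\quad b_\alpha\sim_jb_\beta \]
has finitely many classes. As $\{0,1\}^\NN$ is uncountable, there is $\alpha$ whose class is not a singleton for any $j$. So we can choose $\alpha_j\neq\alpha$ such that $b_{\alpha_j}\sim_jb_\alpha$, and the numbers
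\[ \ell_j=\min\{\ell\colon \alpha_j|\ell\neq\alpha|\ell\} \]
strictly increase. By Claim \ref{cl:Filtration}, the sequence $v_j=b_\alpha^{-1}b_{\alpha_j}$ is negligible.

By Lemma \ref{le:Negl}(2), it suffices to show that $(z^{I_j})$ has a negligible subsequence. Passing to a subsequence of $(I_j)$, while keeping $(\alpha_j)$ unchanged, we can assume that $m_n\geq\ell_j$ whenever $n\in I_j$. Put
\[ T_n=\{\alpha_j|m_n\colon j \text{ is such that } n\in I_j\}. \]
Then $\alpha|m_n\notin T_n$. Moreover, $\alpha_j|m_n\in T_n$ only if $n\in I_j$. Indeed, if $\alpha_j|m_n=\alpha_i|m_n$ and $n\in I_i$, then $\ell_i\leq m_n$, so $\ell_j=\ell_i$ and $j=i$.

Let $h(n)\in G_n$ be the element that flexibility provides for $T_n$. It commutes with $b_\alpha(n)$. It conjugates $b_{\alpha_j}(n)$ to $b_{\alpha_j}(n)z(n)$ if $n\in I_j$, and commutes with it otherwise. Thus the single element $h\in G$ satisfies
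\[ z^{I_j}=v_j^{-1}\,hv_jh^{-1}\qquad\text{for all } j. \]
This sequence is negligible by Lemma \ref{le:Negl}(1).
\end{proof}

\begin{proposition}\label{pr:Product}
Let $G_n$ be countable discrete groups. Suppose that there is $k$ such that, for every $m$ and all sufficiently large $n$, each element of $G_n$ is a product of $k$ elements that are $m$-flexible. Then $G=\prod_nG_n$ has automatic continuity for actions.
\end{proposition}

\begin{proof}
Let $G$ act by homeomorphisms on a second countable space $X$. Apart from finitely many coordinates, each $g\in G$ is a product of $k$ elements to which Lemma \ref{le:Flex} applies. Hence
\begin{equation}\label{eq:Pieces}
(g^{I_j})_j \text{ is negligible whenever } g\in G \text{ and } \min I_j\to\infty.
\end{equation}

Suppose that the action is not continuous. Then there are $g_j\to e$, $x_j\to x$, and a neighborhood $U$ of $x$ with $g_jx_j\notin U$ for all $j$. We can assume that $x_j\in U_j$, where $(U_j)$ is a decreasing basis of open neighborhoods of $x$. For each $j$, apply \eqref{eq:Pieces} to $g_j$ and the sets $[r,\infty)$, $r\in\NN$, to find $r_j$ such that
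\[ y_j=g_j^{[r_j,\infty)}x_j\in U_j. \]
Then $y_j\to x$. The sets $I_j=\{n<r_j\colon g_j(n)\neq e\}$ are finite, and $\min I_j\to\infty$. Passing to a subsequence, we can assume that they are pairwise disjoint. Let $g\in G$ agree with $g_j$ on $I_j$ for every $j$. By \eqref{eq:Pieces},
\[ g_jx_j=g^{I_j}y_j\to x, \]
a contradiction.
\end{proof}

For a finite group $S$, let $\dim S$ be the least $d$ such that $S$ embeds in $\GL_d(K)$ for some field $K$. We will use the classification of finite simple groups, and the following theorem of Liebeck and Shalev \cite[Theorem 1.1]{LS}. There is a constant $c$ such that, for every non-abelian finite simple group $S$ and every non-trivial conjugacy class $C\subseteq S$, we have $C^k=S$ whenever $k\geq c\log|S|/\log|C|$.

\begin{lemma}\label{le:Simple}
There is $k$ with the following property. For every $m$, if $S$ is a finite simple group and $\dim S$ is sufficiently large, then each element of $S$ is a product of $k$ elements that are $m$-flexible.
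\end{lemma}

\begin{proof}
By the classification, $S$ is an alternating group of large degree or a classical group of large dimension. It suffices to find an $m$-flexible element whose conjugacy class $C$ has $\log|S|/\log|C|$ bounded by an absolute constant.

Let $r\geq2^{m+2}$, and let $2l$ be the largest multiple of $2^{m+2}$ not exceeding $r$. Then $l>r/4$. Let $H_m$ act on $2l$ points, viewed as an even number of copies of $\FF_2^m\times\FF_2$. It acts by even permutations. After renumbering the points, we see that
\[ z=(1,l+1)(2,l+2)\cdots(l,2l) \]
is $m$-flexible in $\Alt(r)$. Its conjugates by the even permutations of $\{1,\ldots,l\}$ are distinct. So for $S=\Alt(r)$ we have $|C|\geq l!/2$, which gives the required bound.

Let $S$ be a classical group over $\FF_q$ with natural module of dimension $d$, so that $|S|\leq q^{2d^2}$. Put $r=\lfloor d/2\rfloor-1$. There is a homomorphism $\SL_r(q)\to S$ with central kernel. This is clear in the linear case. In the other cases, let $\SL_r(q)$ act on a dual pair of totally singular subspaces of dimension $r$, and note that it is perfect. View $\Alt(r)$ as a group of permutation matrices in $\SL_r(q)$. The image of $z$ in $S$ is $m$-flexible. The conjugates of $z$ in $\SL_r(q)$ include the matrices
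\[ \begin{pmatrix}0&B&0\\ B^{-1}&0&0\\ 0&0&I\end{pmatrix},\qquad B\in\SL_l(q). \]
Counting only unitriangular $B$, and dividing by the order of the center, we get $|C|\geq q^{l(l-1)/2-1}$. This again gives the required bound.
\end{proof}

In the next theorem, the equivalence of (3) and (4) for non-abelian factors is due to Thomas \cite{Th}.

\begin{theorem}\label{th:Simple}
Let $G=\prod_{n\in\NN}S_n$, where each $S_n$ is a finite simple group. The following are equivalent:
\begin{enumerate}
\item $G$ has automatic continuity for actions;
\item every homomorphism from $G$ into a separable group is continuous;
\item every subgroup of countable index in $G$ is open;
\item $\dim S_n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (4) implies (1) by Lemma \ref{le:Simple} and Proposition \ref{pr:Product}. We saw in Section 2 that (1) implies (2). The action on cosets shows that (2) implies (3).

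For the remaining implication, we recall the argument of Thomas. If (4) fails, there is $d$ such that infinitely many $S_n$ embed in groups $\GL_d(K_n)$, with $K_n$ countable fields. A non-principal ultraproduct over these indices gives a non-trivial homomorphism $G\to\GL_d(K)$, with $|K|\leq2^{\aleph_0}$, that vanishes on the dense subgroup $\bigoplus_nS_n$. For every field $K$ of size at most $2^{\aleph_0}$, the group $\GL_d(K)$ acts faithfully on a countable set (\cite{Th}, \cite{Ka}). The stabilizer in $G$ of some point of this set is then a proper dense subgroup of countable index, so (3) fails.
\end{proof}

\begin{corollary}\label{co:LC}
The compact group $\prod_{n\geq5}\Alt(n)$ has automatic continuity for actions. So does some topologically simple, non-discrete, locally compact Polish group.
\end{corollary}

\begin{proof}
The first statement follows from Proposition \ref{pr:Product} and the alternating case of Lemma \ref{le:Simple}. For the second, we use a group of the kind constructed by Willis \cite{Wi}. Partition $\NN$ into sets $J_n$ with $|J_n|=n$, $n\geq5$. Let $L$ be generated by $G=\prod_n\Alt(J_n)$ and the group $A$ of finitary even permutations of $\NN$. Each element of $A$ centralizes an open subgroup of $G$, so $L$ is a locally compact Polish group with $G$ as an open subgroup. The subgroup $A$ is simple, normal, and dense, and its centralizer is trivial. Hence $L$ is topologically simple. An action of $L$ by homeomorphisms is continuous as soon as its restriction to $G$ is.
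\end{proof}

We now return to groups of measurable functions. If $\Gamma$ is a non-trivial countable discrete group, then all conjugacy classes in $L_0(\Gamma)$ are meager, by \cite[Theorem 3.1]{KM}. Still, the conclusion of Theorem \ref{th:Ample} can hold. Recall that Hall's universal group \cite{Ha} is the countable locally finite group that contains every finite group, and in which isomorphisms between finite subgroups are induced by conjugation.

\begin{corollary}\label{co:L0}
Let $\Gamma$ be a countable discrete group. Suppose that there is $k$ such that, for every $m$, each element of $\Gamma$ is a product of $k$ elements that are $m$-flexible. Then $L_0(\Gamma)$ has automatic continuity for actions. This applies to Hall's universal group.
\end{corollary}

\begin{proof}
Fix an action by homeomorphisms on a second countable space, and let $f_j\to e$ in $L_0(\Gamma)$. After passing to a subsequence, $(f_j(t))_j$ is eventually equal to $e$ for almost every $t$. There are only countably many such sequences in $\Gamma$. So, up to a null set, $[0,1]$ splits into sets $E_0,E_1,\ldots$ of positive measure on each of which every $f_j$ is constant. This partition defines a homomorphism $\Gamma^\NN\to L_0(\Gamma)$, and $(f_j)$ is the image of a sequence converging to $e$ in $\Gamma^\NN$. By Proposition \ref{pr:Product}, $(f_j)$ is negligible. Now apply parts (2) and (3) of Lemma \ref{le:Negl}.

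In Hall's group, every involution is conjugate to the element $z$ in a copy of $H_m$, so it is $m$-flexible for all $m$. Every element is conjugate to a cycle in a copy of a finite symmetric group, and hence is a product of two elements of order at most $2$. Thus $k=2$ works.
\end{proof}

\section{Actions on the category algebra}

Glasner, Tsirelson, and Weiss \cite{GTW} showed that a continuous action of the unitary group on a measure algebra need not come from a Borel action on points. For Baire category, the situation is the opposite, even when no continuity is assumed. The algebra of Borel subsets of a Polish space $Z$ modulo meager sets is isomorphic to the algebra $\RO(Z)$ of regular open sets. It is complete, and it has a countable {\em dense} subset, that is, a countable set of non-zero elements with a member below each non-zero element. The proof below applies automatic continuity to a space that is not Hausdorff.

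\begin{theorem}\label{th:Category}
Let $G$ be a Polish group with automatic continuity for actions, and let $\BB$ be a complete Boolean algebra with a countable dense subset $D$. For every action of $G$ on $\BB$ by automorphisms, there are a continuous action of $G$ on a compact metrizable space $Z$ and an equivariant isomorphism between $\BB$ and $\RO(Z)$.
\end{theorem}

\begin{proof}
Give $\BB$ the topology generated by the sets $O_b=\{a\colon a\wedge b\neq0\}$. It is second countable, since $O_b=\bigcup\{O_c\colon c\in D,\ c\leq b\}$. As $gO_b=O_{gb}$, the group acts by homeomorphisms, and hence continuously. In particular, the sets
\[ \{g\colon ga\leq b\}=\{g\colon ga\notin O_{\neg b}\} \]
are closed. Let $d$ be a compatible right-invariant metric on $G$, and fix $b\in D$. The sets $\{g\colon gc\leq b\}$, $c\in D$, cover $G$, so one of them has an interior point $g_0$. Putting $a=g_0c$, we find $\epsilon>0$ such that $ga\leq b$ whenever $d(g,e)<\epsilon$.

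Let $S$ be the Stone space of $\BB$. Since $\BB$ is complete, bounded sets have suprema in the lattice $C(S)$ of real continuous functions. Put $\phi(g)=\max\{0,1-d(g,e)/\epsilon\}$, and define in this lattice
\[ u_b=\sup_{g\in G}\phi(g)\mathbf{1}_{ga}. \]
Then $\mathbf{1}_a\leq u_b\leq\mathbf{1}_b$. For $h\in G$, we have $h.u_b=\sup_g\phi(h^{-1}g)\mathbf{1}_{ga}$, so right-invariance of $d$ gives $\|h.u_b-u_b\|\leq d(h,e)/\epsilon$.

It follows that the closed unital algebra generated by all $h.u_b$, for $h\in G$ and $b\in D$, is separable, and that $G$ acts on it continuously. By Gelfand duality, it equals $C(Z)$ for a compact metrizable space $Z$ with a continuous action of $G$, and we obtain an equivariant continuous surjection $\pi\colon S\to Z$. A proper closed subset of $S$ misses some $b\in D$, so the non-zero function $u_b\in C(Z)$ vanishes on its image. Thus $\pi$ is irreducible. Therefore $O\mapsto\operatorname{int}\overline{\pi^{-1}(O)}$ is an equivariant isomorphism of $\RO(Z)$ onto $\RO(S)=\BB$.
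\end{proof}

\begin{remark}
Second countability cannot be weakened to separability in Theorem \ref{th:Ample}, since the action of $S_\infty$ on $\beta\NN$ is not continuous.

Under the continuum hypothesis, the analogue for Borel automorphisms also fails, for every uncountable Polish group $G$. Write $G$ as the union of a strictly increasing continuous chain of countable subgroups $G_\alpha$, $\alpha<\omega_1$. By counting, some union $A$ of sets of the form $G_{\alpha+1}\setminus G_\alpha$ is not Borel. Each set $gA\triangle A$ is countable, so
\[ g.(y,t)=\big(gy,\ t+\mathbf{1}_A(gy)+\mathbf{1}_A(y)\big) \]
defines an action on $G\times\FF_2$ by Borel automorphisms. Its orbit maps are not Borel.
\end{remark}

We leave open whether automatic continuity implies automatic continuity for actions for every Polish group. Natural test cases are $\Aut(\QQ,<)$ and the homeomorphism groups of compact manifolds, which have automatic continuity by \cite{RSo} and \cite{Mann}.

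\end{document}
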